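\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,enumerate,fullpage,mathtools}
\usepackage[breaklinks]{hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\DdR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
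\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title{Selmer groups for GSp(4) at every integer: twists of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove the Bloch--Kato rank formula at all non-central integers simultaneously, together with Jannsen's conjecture on $H^2$, for many twists of prime conductor of the Galois representations attached to cohomological cusp forms on $\GSp_4$ with full monodromy. The prime $p$ is arbitrary, and there is no ordinarity or residual hypothesis. The proof applies to general geometric Galois representations, and rests on the equidistribution of tame height pairings.
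\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conjecture of Bloch and Kato \cite{BK} predicts the dimension of the Selmer group $H^1_\f(\QQ, V(j))$ of a geometric Galois representation $V$ for every integer $j$. The known methods tend to reach either a few special integers, or all integers outside a finite set which they cannot locate. In this paper we treat all the integers at once, at the price of twisting $V$ by a Dirichlet character of prime conductor.

The case which motivated this work is the four-dimensional representation $W_\Pi$ attached to a cohomological cuspidal automorphic representation $\Pi$ of $\GSp_4$, of weight $(k_1, k_2)$. Loeffler, Skinner and Zerbes \cite{LSZ} built an Euler system for $W_\Pi^*$ out of motivic classes lying in $H^1_\f(\QQ, W_\Pi^*(-q))$ for $0 \le q \le k_2 - 3$. Under hypotheses including ordinarity and large residual image, they showed that this group is a line if their class is non-zero. Loeffler and Zerbes \cite{LZ} later proved an explicit reciprocity law, and deduced the conjecture in analytic rank zero at the critical twists, for $\Pi$ of level one and sufficiently regular weight. At a given non-critical twist, this approach depends on the non-vanishing of a class or of a $p$-adic $L$-value, which it does not decide.

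Suppose only that $W_\Pi$ has Zariski-dense image in $\GSp_4$. We shall find Dirichlet characters $\chi$, of prime conductor $\ell$ and order $p^i$, such that
\[
 \dim H^1_\f\big(\QQ, W_\Pi^*(-q) \otimes \chi\big) =
 \begin{cases}
  2 & \text{for all $q < 0$,}\\
  1 & \text{for all $0 \le q \le k_2 - 3$,}\\
  0 & \text{for all $q \ge k_2 - 2$.}
 \end{cases}
\]
This is the order of vanishing of the $L$-function at every integer other than the central point, and hence at every integer if $k_1 - k_2$ is odd (Theorem \ref{thm:gsp4}). For the same $\chi$ and every $q$, the Selmer group injects into local cohomology at $p$, and the global $H^2$ is accounted for by local terms, as in Jannsen's conjecture \cite{Jannsen}. Such characters are the rule in the following sense. Let $\ell$ run over the primes which split in a certain Kummer field $K_k$, and let $1 \le i \le k$. Then the proportion of pairs $(\ell, i)$ for which all of this holds tends to $1$ as $k \to \infty$.

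The argument uses nothing about $\GSp_4$ beyond its monodromy, and our main result, Theorem \ref{thm:main}, concerns general irreducible geometric representations. One consequence is that \emph{every} absolutely irreducible geometric representation on which complex conjugation is not scalar has infinitely many Dirichlet twists whose Selmer groups are as small as global duality allows, at every integer (Corollary \ref{cor:every}).

We should say plainly what is not proved. The statement one would most like to have is the displayed formula for $\chi = 1$, and our method does not give it. Nor do we show that the classes of \cite{LSZ} are non-zero, or that the central $L$-value is non-zero when the central Selmer group vanishes.

Vanishing theorems for Selmer groups away from the centre include those of Soul\'e \cite{Soule} for Artin--Tate motives, Kato \cite{Kato} for modular forms, and Newton--Thorne \cite{NT} and A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} for adjoint representations. Twisting in order to make a Selmer group small is the method of Mazur--Rubin \cite{MR} and Smith \cite{Smith}, who work with conductors having many prime factors. Its analytic counterpart is the theory of horizontal $p$-adic $L$-functions \cite{KN, FN}.

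Our starting point is instead the height pairing attached to a tamely ramified extension by Mazur and Tate \cite{MT}. We use the description of heights by cochains, for which see Nekov\'a\v{r} \cite{Nekovar}, and the principle, going back to Perrin-Riou and Schneider, that a non-degenerate height controls the Selmer group over the extension. The observation that such a pairing is governed by a Frobenius element in a two-step nilpotent extension has precedents in the theory of governing fields \cite{Stevenhagen}, and in the work of Ribet and Jacquinot--Ribet on $1$-motives \cite{Ribet, JR}. What we add is a means of handling infinitely many twists with a single prime $\ell$, without any control of the residual representation.

\subsection*{Outline of the paper}

\subsubsection*{The height pairing}
To almost every element $g$ of a certain closed subgroup $G_\infty$ of the Galois group, we attach in \S\ref{sect:height} a pairing $h_g$ between a Selmer group and its dual Selmer group. One should think of $g$ as a limit of Frobenius elements at primes $\ell$ tending $p$-adically to $1$. Multiplying $g$ by a commutator translates $h_g$, and Kummer theory (\S\ref{sect:kummer}) supplies enough translations to make $h_g$ non-degenerate on the left for almost all $g$.

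The integers are dense in a one-dimensional space of cyclotomic twists, and we need a single $g$ to work on the whole of this space. For the Selmer groups which govern large $|j|$, the pairing is given by a rectangular matrix, so degeneracy has codimension at least two. We show in \S\ref{sect:interp} that a one-parameter family of such pairings almost surely avoids it.

\subsubsection*{Descent}
Let $\ell$ be a prime whose Frobenius is close to such a $g$. In \S\ref{sect:descent} we use the reciprocity law for the Brauer group to produce a polynomial which annihilates a Selmer module over the cyclic extension of conductor $\ell$. We control the valuation of its lowest coefficient, and nothing else. This is enough to bound the number of slopes of its Newton polygon, and hence the number of orders $p^i$ for which a twisted Selmer group can be non-zero. The exceptional orders can be taken to be the same for all nearby cyclotomic twists, so compactness completes the proof in \S\ref{sect:selmer}.

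\section{General notation}

\begin{itemize}
 \item We fix a prime $p$, and a finite set of primes $S$ containing $p$. We write $G_S$ for the Galois group of the maximal extension of $\QQ$ unramified outside $S \cup \{\infty\}$, and $G_v$ for a decomposition group at $v$.

 \item We set $K_k = \QQ\big(\mu_{2p^k},\ v^{1/p^k} : v \in S\big)$ and $K_\infty = \bigcup_k K_k$. The subgroup of $G_S$ fixing $K_\infty$ is $G_\infty$, and it carries its Haar probability measure.

 \item We let $\cP_k$ be the set of primes $\ell \notin S$ which split completely in $K_k$. For $\ell \in \cP_k$ and $1 \le i \le k$, the \emph{$i$-th layer} is the set of Dirichlet characters of conductor $\ell$ and order $p^i$. Since $-1$ and the primes of $S$ are $p^k$-th powers modulo $\ell$, these characters are trivial on $G_v$ for all $v \in S \cup \{\infty\}$.

 \item We write $\Gamma = \Gal(\QQ(\mu_{p^\infty})/\QQ)$, $\Lambda = \Zp[[\Gamma]]$ and $\cW = \Hom(\Gamma, \Zp^\times)$. With the supremum metric, $\cW$ is compact, and is covered by $O(\varepsilon^{-1})$ balls of radius $\varepsilon$.

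 \item For a $p$-adic representation $V$ of $G_S$ and $\psi \in \cW$, we put $V_\psi = V \otimes \psi$ and $V' = V^*(1)$. The dimension of the subspace fixed by complex conjugation is $d^+(V)$. We set
 \[ G_\infty^\circ = \{ g \in G_\infty : g - 1 \text{ is invertible on } V \}, \qquad \nu(V) = \text{the measure of } G_\infty^\circ. \]
 The open set $G_\infty^\circ$ is unchanged if $V$ is replaced by $V_\psi$ or $V'$.

 \item All cochains are continuous. Our conventions are $(\dd u)(g) = gu - u$ in degree $0$, and
 \[ (\dd c)(g, h) = g\, c(h) - c(gh) + c(g), \qquad (\alpha \cup \beta)(g, h) = \langle \alpha(g), g\, \beta(h) \rangle \]
 in degree $1$. We fix a basis of $\Zp(1)$, in order to regard elements of $\Qp(1)$ as numbers.
\end{itemize}

In \S\S\ref{sect:prelim}--\ref{sect:descent}, $V$ is an irreducible representation of $G_S$ over $\Qp$ with $\nu(V) > 0$, and $T \subset V$ is a stable lattice. In particular $V_\psi$ and $V_\psi'$ have no Galois invariants. We write $D$ for the division algebra $\End_{G_S}(V)$. It acts on $V'$ on the right, with $\langle dv, v' \rangle = \langle v, v'd \rangle$.

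\section{Preliminaries I: Selmer groups}
\label{sect:prelim}

\subsection{Selmer structures}

\begin{definition}
 A \emph{Selmer structure} $\cF$ on $V$ is a collection of $D$-stable subspaces $\cF_v \subseteq H^1(\QQ_v, V)$ for $v \in S$. We write $A \subseteq H^1(G_S, V)$ for the space of classes lying in $\cF_v$ for all $v \in S$, and $B \subseteq H^1(G_S, V')$ for the space of classes lying in the orthogonal complement $\cF_v^\perp$ for all $v \in S$.
\end{definition}

Thus $A$ is a left, and $B$ a right, vector space over $D$. Poitou--Tate duality and the Euler characteristic formula \cite[Chapter VIII]{NSW} give
\begin{equation}
 \label{eq:GW}
 \dim A - \dim B = \sum_{v \in S} \big( \dim \cF_v - \dim H^0(\QQ_v, V) \big) - d^+(V).
\end{equation}

Let $\ell \in \cP_k$ and let $\chi$ belong to one of its layers. We write $V \otimes \chi$ for $V \otimes_{\Qp} \Qp(\chi)$. The inertia group at $\ell$ acts on this space through a non-trivial character, so
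\begin{equation}
 \label{eq:atl}
 H^*(\QQ_\ell, V \otimes \chi) = 0.
\end{equation}
We let $H^1_{\cF}(V \otimes \chi)$ be the space of classes in $H^1(G_{S \cup \{\ell\}}, V \otimes \chi)$ which lie in $\cF_v \otimes \Qp(\chi)$ for all $v \in S$. This makes sense because $\chi$ is trivial on $G_v$.

\subsection{Two examples}

If $V$ is de Rham at $p$, the \emph{Bloch--Kato structure} is $\cF_v = H^1_\f(\QQ_v, V)$. Then $A = H^1_\f(\QQ, V)$, $B = H^1_\f(\QQ, V')$ and $H^1_{\cF}(V \otimes \chi) = H^1_\f(\QQ, V \otimes \chi)$. By \cite[\S 3]{BK}, formula \eqref{eq:GW} becomes
\begin{equation}
 \label{eq:delta}
 \dim H^1_\f(\QQ, V) - \dim H^1_\f(\QQ, V') = \delta(V) \coloneqq \dim \big(\DdR(V)/\Fil^0\big) - d^+(V).
\end{equation}
This formula holds, with any coefficient field, for every geometric representation such that neither it nor its Tate dual has Galois invariants.

The \emph{cyclotomic structure} is defined for any $V$ by
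\[ \cF_v^{\cyc} = \ker\big( H^1(\QQ_v, V) \to H^1(H_v, V) \big) = H^1(\Gamma_v, V^{H_v}), \]
where $H_v$ is the absolute Galois group of $\QQ_v(\mu_{p^\infty})$, and $\Gamma_v \subseteq \Gamma$ is the decomposition group. Since $\Gamma_v$ is the product of $\Zp$ and a finite group, $\cF_v^{\cyc}$ has the same dimension as $H^0(\QQ_v, V)$. For $v \ne p$ it is therefore the unramified subspace. For this structure, \eqref{eq:GW} reads
\begin{equation}
 \label{eq:cyc}
 \dim B - \dim A = d^+(V).
\end{equation}

\subsection{Divisible coefficients}

\begin{lemma}
 \label{lem:finite}
 Let $W = V/T$.
 \begin{enumerate}[(a)]
  \item The kernel of $H^1(\QQ_v, W) \to H^1(H_v, W)$ contains the image of $\cF_v^{\cyc}$ with finite index.
  \item Let $\cF$ be a Selmer structure, and for $v \in S$ let $L_v \subseteq H^1(\QQ_v, W)$ contain the image of $\cF_v$ with finite index. Then the group of classes in $H^1(G_S, W)$ lying in $L_v$ for all $v \in S$ contains the image of $A$ with finite index.
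 \end{enumerate}
\end{lemma}

\begin{proof}
 The kernel in (a) is $H^1(\Gamma_v, W^{H_v})$, and $V^{H_v}/T^{H_v}$ has finite index in $W^{H_v}$. The claim follows because the cohomology of $\Gamma_v$ with values in a finitely generated $\Zp$-module is finitely generated.

 For (b), we may assume that $L_v$ is the image of $\cF_v$. The map $H^1(G_S, V) \to H^1(G_S, W)$ has finite cokernel, and its kernel is a lattice. The classes in $H^1(G_S, V)$ which map into every $L_v$ have bounded image in $\bigoplus_v H^1(\QQ_v, V)/\cF_v$. They are therefore bounded modulo $A$, which gives the result.
\end{proof}

\section{Preliminaries II: Kummer theory}
\label{sect:kummer}

Let $G_1$ be the kernel of the action of $G_S$ on $V \oplus \Qp(1)$. In this section $U$, $U_1$, $U_2$ denote representations of the form $V_\psi$ or $V_\psi'$. The arguments are standard; compare \cite{Serre, Ribet}.

\subsection{Restriction of classes}

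\begin{lemma}
 \label{lem:res}
 The restriction map $H^1(G_S, U) \to \Hom(G_1, U)$ is injective.
\end{lemma}

\begin{proof}
 Let $J = G_S/G_1$, a compact $p$-adic Lie group with Lie algebra $\mathfrak{j}$. The kernel is $H^1(J, U)$, which equals $H^1(\mathfrak{j}, U)^J$ by Lazard's comparison theorem \cite[V.2.4.10]{Lazard}. By Clifford's theorem, $U$ and the faithful representation $V \oplus \Qp(1)$ are semisimple under $\mathfrak{j}$. Hence $\mathfrak{j}$ is reductive. A reductive Lie algebra has no cohomology with values in a non-trivial simple module \cite[Theorem 10]{HS}, so $H^1(\mathfrak{j}, U) \subseteq \Hom(\mathfrak{j}, U^{\mathfrak{j}})$.

 If $U^{\mathfrak{j}} = 0$ we are done. Otherwise $U$, being irreducible, has finite image. Then $J \to \Gamma$ has finite kernel, so $J$ acts trivially on $\mathfrak{j}$, and $\Hom(\mathfrak{j}, U)^J = \Hom(\mathfrak{j}, U^J) = 0$.
\end{proof}

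\subsection{Independence of classes}

\begin{proposition}
 \label{prop:kummer}
 Let $C_i \subseteq H^1(G_S, U_i)$ be a subspace stable under $D_i = \End_{G_S}(U_i)$, for $i = 1, 2$. Then the evaluation map $G_1 \to \Hom_{D_1}(C_1, U_1)$ has open image. If $U_1 \not\cong U_2$, then so does
 \[ G_1 \to \Hom_{D_1}(C_1, U_1) \oplus \Hom_{D_2}(C_2, U_2). \]
\end{proposition}

\begin{proof}
 The image is a compact subgroup stable under $G_S$, so it is a lattice in a subrepresentation. Choosing bases, we identify the target with $U_1^{r_1}$ or $U_1^{r_1} \oplus U_2^{r_2}$. A proper subrepresentation is killed by a non-zero equivariant map to one of the $U_i$. Such a map gives a non-trivial $D_i$-linear combination of the basis of $C_i$ which vanishes on $G_1$, contradicting Lemma \ref{lem:res}.
\end{proof}

\section{Construction of the tame height pairing}
\label{sect:height}

Throughout this section we fix a Selmer structure $\cF$ on $V$.

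\subsection{The pairing attached to a Galois element}

We recall that $H^2(G_S, \mu_{p^n})$ is the $p^n$-torsion in the Brauer group of $\ZZ[1/S]$. Consequently
\begin{equation}
 \label{eq:hasse}
 \ker\Big( H^2(G_S, \Zp(1)) \to \bigoplus_{v \in S} H^2(\QQ_v, \Zp(1)) \Big) \quad \text{is killed by $2$.}
\end{equation}
Let $\alpha$ and $\beta$ be cocycles representing classes in $A$ and $B$. Their cup product is locally trivial, so $\alpha \cup \beta = \dd c$ for some cochain $c : G_S \to \Qp(1)$.

Let $\sigma \in G_S$ be such that $\sigma - 1$ is invertible on $V$, and put
\[ u = (\sigma - 1)^{-1} \alpha(\sigma), \qquad \alpha^\sigma = \alpha - \dd u, \qquad c^\sigma = c - u \cup \beta. \]
Then $\alpha^\sigma$ is the unique cocycle in the class of $\alpha$ which vanishes at $\sigma$, and we have
\begin{equation}
 \label{eq:csigma}
 \dd c^\sigma = \alpha^\sigma \cup \beta, \qquad c^\sigma(\sigma) = c(\sigma) - \big\langle (\sigma - 1)^{-1} \alpha(\sigma), \beta(\sigma) \big\rangle.
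\end{equation}

Let $\cB$ be the space of $\Qp$-bilinear forms $h$ on $A \times B$ satisfying $h(d\alpha, \beta) = h(\alpha, \beta d)$ for all $d \in D$. We call $h$ \emph{non-degenerate} if its left kernel is zero.

\begin{proposition}
 For $g \in G_\infty^\circ$, the number $h_g(\alpha, \beta) \coloneqq c^g(g)$ depends only on the classes of $\alpha$ and $\beta$. This defines a continuous map $G_\infty^\circ \to \cB$, $g \mapsto h_g$.
\end{proposition}

\begin{proof}
 The group $H^1(G_S, \Qp(1))$ is spanned by the Kummer classes of the primes in $S$. By the definition of $K_\infty$, every cocycle with values in $\Qp(1)$ therefore vanishes on $G_\infty$. So $h_g(\alpha, \beta)$ is the value at $g$ of \emph{any} cochain with coboundary $\alpha^g \cup \beta$.

 This description depends only on the class of $\alpha$. Adding $\dd u'$ to $\beta$ changes the cochain by $-\alpha^g \cup u'$, which vanishes at $g$. Bilinearity and compatibility with $D$ are clear from the same description, and continuity follows from \eqref{eq:csigma}.
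\end{proof}

\subsection{Translation by commutators}

Let $N$ be the closure of the commutator subgroup of $G_1$. It is contained in $G_\infty$, since $K_\infty$ is abelian over $\QQ(\mu_{p^\infty})$, and $G_\infty^\circ$ is a union of cosets of $N$.

\begin{proposition}
 \label{prop:translate}
 There is a continuous homomorphism $\kappa : N \to \cB$ such that $h_{gn} = h_g + \kappa(n)$ for $g \in G_\infty^\circ$ and $n \in N$. For $\sigma, \tau \in G_1$ we have
 \[ \kappa(\sigma\tau\sigma^{-1}\tau^{-1})(\alpha, \beta) = \langle \alpha(\tau), \beta(\sigma) \rangle - \langle \alpha(\sigma), \beta(\tau) \rangle. \]
\end{proposition}

\begin{proof}
 The cocycles $\alpha$ and $\beta$ are homomorphisms on $G_1$, so they vanish on $N$. The relation $\dd c = \alpha \cup \beta$ then gives $c(gn) = c(g) + c(n)$ for $g \in G_\infty$ and $n \in N$. Since $\alpha$, $\beta$ and the action on $V$ are constant on $gN$, the first assertion holds with $\kappa(n)(\alpha, \beta) = c(n)$.

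 If $n = \sigma\tau\sigma^{-1}\tau^{-1}$, then $\sigma\tau = n \cdot \tau\sigma$, and so $c(n) = c(\sigma\tau) - c(\tau\sigma)$. The formula follows from the identity $c(\sigma\tau) = c(\sigma) + c(\tau) - \langle \alpha(\sigma), \beta(\tau) \rangle$.
\end{proof}

The image $\kappa(N)$ is a lattice in a subspace $\cB_0 \subseteq \cB$.

\begin{proposition}
 \label{prop:span}
 If $V \not\cong V'$, then $\cB_0 = \cB$.
\end{proposition}

\begin{proof}
 By Propositions \ref{prop:kummer} and \ref{prop:translate}, $\cB_0$ contains the form $\langle f(\alpha), f'(\beta) \rangle$ for all $D$-linear maps $f : A \to V$ and $f' : B \to V'$. Choose $D$-bases of $A$ and $B$, with coordinate functions $x_i$ and $x_j'$. We obtain the forms $\langle x_j'(\beta) x_i(\alpha) v, v' \rangle$ for all $v \in V$ and $v' \in V'$. These span $\cB = \Hom(B \otimes_D A, \Qp)$, because every linear functional on $D$ has the form $d \mapsto \langle dv, v' \rangle$.
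\end{proof}

In this case $h_g$ is thus equidistributed in a coset of a lattice of $\cB$, as $g$ runs over a coset of $N$.

\subsection{Non-degeneracy}

\begin{theorem}
 \label{thm:nondeg}
 Suppose that one of the following holds:
 \begin{enumerate}[(i)]
  \item $\dim A \le \dim B$, and $V \not\cong V'$;
  \item $\dim A < \dim B$;
  \item there is an isomorphism $V \cong V'$, given by an alternating pairing, which identifies $A$ with $B$.
 \end{enumerate}
 Then $h_g$ is non-degenerate for almost all $g \in G_\infty^\circ$.
\end{theorem}

\begin{proof}
 It suffices to find one non-degenerate $b \in \cB_0$. Indeed, $h_g + tb$ is then non-degenerate for large $t \in \Qp$, so the degenerate forms are a proper algebraic subset of $h_g + \cB_0$. The map $\kappa$ carries Haar measure on $N$ to Haar measure on $\kappa(N)$. So the degenerate elements form a null subset of each coset $gN$, and we conclude by Fubini's theorem.

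 If $V \not\cong V'$, the existence of $b$ follows from Proposition \ref{prop:span}. Suppose then that we are in case (ii) or (iii), and identify $V'$ with $V$ by a pairing $(\ ,\ )$, which in case (iii) is the given one. There is a bijection $d \mapsto d^*$ of $D^\times$ with $(dv, w) = (v, d^*w)$. Both $A$ and $B$ are now left $D$-subspaces of $H^1(G_S, V)$. Applying Proposition \ref{prop:kummer} to $C = A + B$, we see that $\cB_0$ contains the form
 \[ (f\alpha, f'\beta) - (f'\alpha, f\beta) \]
 for all $f, f' \in \Hom_D(C, V)$.

 Choose a $D$-basis $(e_i)$ of $C$ which contains bases of $A \cap B$, $A$ and $B$, with coordinate functions $x_i$. Choose $v, w \in V$ with $(v, w) \ne 0$ and $(w, v) \ne 0$. Then $\cB_0$ contains
 \[ b_{ij}(\alpha, \beta) = \big(x_i(\alpha) v,\ x_j(\beta) w\big) - \big(x_j(\alpha) w,\ x_i(\beta) v\big) \]
 for all $i$ and $j$.

 In case (iii), take $b = \sum_i b_{ii}$. If $\alpha \in A$ has $x_i(\alpha) = d \ne 0$, then $b(\alpha, (d^*)^{-1} e_i) = 2(v, w) \ne 0$.

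 In case (ii), we form disjoint pairs of distinct basis vectors, so that every basis vector of $A$ has a partner in $B$. First match those outside $B$ with basis vectors of $B$ outside $A$. Then match those in $A \cap B$ among themselves. If one is left over, match it with an unused basis vector of $B$, which exists since $\dim A < \dim B$. Let $b$ be the sum of the $b_{ij}$ over these pairs, each taken in one order. If $\alpha \in A$ has $x_i(\alpha) = d \ne 0$, and $e_j$ is the partner of $e_i$, then $b(\alpha, (d^*)^{-1} e_j)$ equals $(v, w)$ or $-(w, v)$. So it is non-zero.
\end{proof}

\section{Cyclotomic twists and $p$-adic interpolation}
\label{sect:interp}

For $\psi \in \cW$, let $A_\psi$, $B_\psi$, $h_{g, \psi}$ and $\kappa_\psi$ be the objects attached to the cyclotomic structure on $V_\psi$. The groups $G_1$ and $N$ do not depend on $\psi$. Our aim is to exclude a single null set of $g$ for all $\psi$ at once.

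\subsection{Interpolation of the pairing}

Let $\bT = T \otimes \Lambda$, with $G_S$ acting on $\Lambda$ through its tautological character, and let $\bT' = \Hom_\Lambda(\bT, \Lambda)(1)$. These are paired into $\Lambda(1)$, where now $G_S$ acts trivially on $\Lambda$. Put
\[
 \mathbf{A} = \ker\Big( H^1(G_S, \bT) \to \bigoplus_{v \in S} H^1(\QQ_v, \bT) \Big)[1/p], \qquad \mathbf{B} = H^1(G_S, \bT')[1/p].
\]

\begin{lemma}
 \label{lem:generic}
 All but finitely many $\psi \in \cW$ have the following properties:
 \begin{enumerate}[(a)]
  \item $V_\psi \not\cong V_\psi'$, and $H^0(\QQ_v, V_\psi) = 0$ for all $v \in S$;
  \item the $\Lambda[1/p]$-modules $\mathbf{A}$ and $\mathbf{B}$ are locally free at $\psi$, with fibres $A_\psi$ and $B_\psi$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 An isomorphism $V_\psi \cong V_\psi'$ determines $\psi^{2 \dim V}$, by taking determinants. If $H^0(\QQ_v, V_\psi) \ne 0$, then the restriction of $\psi^{-1}$ to the open subgroup $\Gamma_v$ occurs in $V^{H_v}$. This proves (a). When (a) holds, the cyclotomic structure on $V_\psi$ is zero.

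 The ring $\Lambda[1/p]$ is a finite product of principal ideal domains, and the local and global cohomology groups of $\bT$ and $\bT'$ are finitely generated over $\Lambda$ \cite[\S 4.2]{Nekovar}. So outside a finite set of $\psi$ these groups are locally free, and so is the cokernel of the localisation map defining $\mathbf{A}$. At such $\psi$, cohomology commutes with specialisation, by the long exact sequence for multiplication by a generator of $\ker \psi$. The same is then true of the kernel of localisation, which gives (b).
\end{proof}

We call these $\psi$ \emph{generic}.

\subsection{Uniform non-degeneracy}

\begin{theorem}
 \label{thm:uniform}
 Suppose that complex conjugation does not act on $V$ as $\pm 1$. Then, for almost all $g \in G_\infty^\circ$, the pairing $h_{g, \psi}$ is non-degenerate for every $\psi \in \cW$.
\end{theorem}

\begin{proof}
 By \eqref{eq:cyc} we have $\dim A_\psi < \dim B_\psi$ for every $\psi$. So Theorem \ref{thm:nondeg}(ii) deals with the finitely many non-generic $\psi$. Since $\cW$ is second countable, it remains to treat a small compact neighbourhood $\Omega$ of a given generic point $\psi_0$.

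 Let $r = \dim_D A_{\psi_0}$ and $m = [D : \Qp]$. Choose $\alpha_1, \dots, \alpha_r \in \mathbf{A}$ specialising to a $D$-basis of $A_{\psi_0}$. Choose $\beta_1, \dots, \beta_{r+1} \in \mathbf{B}$ specialising to $D$-independent elements of $B_{\psi_0}$. By Lemma \ref{lem:generic}, these properties persist for $\psi \in \Omega$ if $\Omega$ is small. We may assume $r \ge 1$. Using these elements, we pull back $h_{g, \psi}$ to a form $H_{g, \psi}$ in the fixed space $\cB_r$ of $D$-compatible forms on $D^r \times D^{r+1}$. It suffices to show that, for almost all $g$, the form $H_{g, \psi}$ is non-degenerate for all $\psi \in \Omega$.

 Represent the $\alpha_i$ and $\beta_j$ by cocycles. The module $\Lambda(1)$ is a product of copies of $\Zp(1)$, so \eqref{eq:hasse} applies to it. For $d$ in a $\Qp$-basis of $D$, we can therefore write $(d\alpha_i) \cup \beta_j = \dd c_{d,i,j}$, with $c_{d,i,j}$ valued in a bounded part of $\Lambda(1)[1/p]$. By \eqref{eq:csigma}, the coordinates of $H_{g, \psi}$ are the values at $\psi$ of the elements
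 \[ c_{d,i,j}(g) - \big\langle (g - 1)^{-1} d\alpha_i(g),\ \beta_j(g) \big\rangle \in \Lambda[1/p]. \]
 Here $g - 1$ acts on the factor $V$ alone, because $g$ is trivial on $\QQ(\mu_{p^\infty})$. So $H_{g, \psi}$ is continuous in $(g, \psi)$. The set of $g$ for which it degenerates somewhere on $\Omega$ is therefore closed in $G_\infty^\circ$. By Fubini's theorem, it is enough to show that this set meets each coset $gN$ in a null set.

 Fix $g \in G_\infty^\circ$. On $gN$ the displayed elements are bounded. Hence the forms $H_{gn, \psi}$ lie in a bounded subset of $\cB_r$, and are Lipschitz in $\psi$, uniformly in $n \in N$.

 By Proposition \ref{prop:span}, there are finitely many elements of $N$ whose images under $\kappa_{\psi_0}$ give a basis of $\cB_r$. After shrinking $\Omega$, independently of $g$, their images under $\kappa_\psi$ span the same lattice for all $\psi \in \Omega$. For fixed $\psi$ and random $n$, the form $H_{gn, \psi}$ is equidistributed in a coset of a lattice containing this one. So its distribution has density bounded independently of $\psi$.

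 Let $P \subset D^r$ be the set of vectors with all coordinates in the maximal order of $D$, and one coordinate equal to $1$. Every non-zero $D$-subspace of $D^r$ meets $P$. Let $u \in P$ have $i$-th coordinate $1$. Then $H(u, -)$ is the $i$-th row of $H$ plus a function of the other rows, and a row is an arbitrary element of a space of dimension $(r+1)m$. Hence, uniformly in $(\psi, u) \in \Omega \times P$,
 \[ \operatorname{meas}\big\{ n \in N : \| H_{gn, \psi}(u, -) \| \le \varepsilon \big\} = O\big(\varepsilon^{(r+1)m}\big). \]

 The space $\Omega \times P$ has an $\varepsilon$-net with $O(\varepsilon^{-1 - (r-1)m})$ points. If $H_{gn, \psi}$ is degenerate for some $\psi \in \Omega$, its left kernel meets $P$, and so $\| H_{gn, \psi'}(u', -) \| = O(\varepsilon)$ at some point $(\psi', u')$ of the net. The set of such $n$ thus has measure $O(\varepsilon^{2m - 1})$. Letting $\varepsilon \to 0$ gives the result.
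\end{proof}

\section{Descent to twists of prime conductor}
\label{sect:descent}

\subsection{Statement}

We treat two situations together.
\begin{enumerate}[(I)]
 \item The group $\Theta$ is trivial, and $\cF(1)$ is any Selmer structure on $V$.
 \item The group $\Theta$ is $\Gamma$, and $\cF(\psi)$ is the cyclotomic structure on $V_\psi$ for each $\psi \in \cW$.
\end{enumerate}

\begin{theorem}
 \label{thm:descent}
 Let $\psi_0 \in \Hom(\Theta, \Zp^\times)$ and $g \in G_\infty^\circ$, and suppose that the pairing $h_g$ for $\cF(\psi_0)$ is non-degenerate. Then there exist a compact open neighbourhood $U$ of $g$ in $G_S$, a neighbourhood $\Omega$ of $\psi_0$, and an integer $n$, with the following property.

 For every $k$, and every $\ell \in \cP_k$ with a Frobenius element in $U$, there is a set $I$ of at most $n$ layers such that
 \[ H^1_{\cF(\psi)}(V_\psi \otimes \chi) = 0 \]
 for all $\psi \in \Omega$ and all $\chi$ in the layers outside $I$.
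\end{theorem}

The proof occupies the rest of this section. Replacing $V$ by $V_{\psi_0}$, we assume that $\psi_0 = 1$, and we write $\cF = \cF(1)$ and $W = V/T$.

\subsection{A module of cocycles}

For an abelian quotient $\Xi$ of the absolute Galois group of $\QQ$, let $C(\Xi, W)$ be the module of locally constant functions $\Xi \to W$. The Galois action is $(g\varphi)(\xi) = g \cdot \varphi(\xi g)$, and it commutes with the action of $\Xi$ by translation.

Let $\bW_0 = C(\Theta, W)$. Its $\psi$-eigenspace under $\Theta$ is the Galois module $W_\psi = W \otimes \psi$. For $v \in S$ we define $\cL_v \subseteq H^1(\QQ_v, \bW_0)$ to be the image of $\cF_v$ in case (I), and zero in case (II). In case (II), Shapiro's lemma shows that a class in $H^1(\QQ_v, W_\psi)$ vanishes in $H^1(\QQ_v, \bW_0)$ if and only if it vanishes on $H_v$. So in both cases we have the following facts, the second by Lemma \ref{lem:finite}(a):
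\begin{itemize}
 \item $\cF(\psi)_v$ maps into $\cL_v$ for every $\psi$;
 \item the preimage $L_v \subseteq H^1(\QQ_v, W)$ of $\cL_v$ contains the image of $\cF_v$ with finite index.
\end{itemize}

Let $\ell \in \cP_k$. Fix a decomposition group $G_\ell$, with Frobenius element $\sigma \in G_S$. Let $\Delta$ be the quotient of $\Gal(\QQ(\mu_\ell)/\QQ)$ of order $p^k$, with generator $\gamma$. Let $\lambda : \Delta \to \ZZ/p^k$ be the isomorphism with $\lambda(\gamma) = 1$, which we also regard as a Galois cocycle. Put
\[ \bW = C(\Theta \times \Delta, W), \qquad R = \Zp[[\Theta \times \Delta]], \qquad y = \gamma - 1. \]
Let $\fa$ be the augmentation ideal of $\Zp[[\Theta]]$, and $\fm$ the maximal ideal $(p, \fa, y)$ of $R$. For $v \in S$, the group $G_v$ has trivial image in $\Delta$. So $H^1(\QQ_v, \bW)$ is the group of functions $\Delta \to H^1(\QQ_v, \bW_0)$.

\begin{definition}
 We let $Z$ be the discrete $R$-module of cocycles $G_{S \cup \{\ell\}} \to \bW$ which vanish identically on $G_\ell$, and whose class at each $v \in S$ is a function with values in $\cL_v$. We write $X$ for its Pontryagin dual.
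\end{definition}

We use cocycles in place of classes so that the elements of $Z$ killed by an ideal are simply those whose values are killed by it.

\begin{lemma}
 \label{lem:gens}
 The module $X_{\fm}$ is generated by $t$ elements, for some $t$ independent of $k$ and $\ell$.
\end{lemma}

\begin{proof}
 An element of $Z[\fm]$ has values in $W[p]$. It vanishes on the inertia group at $\ell$, which acts trivially on $W$, so it factors through $G_S$. There are only finitely many cocycles $G_S \to W[p]$. The result follows from the topological form of Nakayama's lemma.
\end{proof}

\subsection{The reciprocity law}

\begin{proposition}
 \label{prop:recip}
 There exist a compact open neighbourhood $U$ of $g$ in $G_S$ and an integer $e \ge 0$, both independent of $k$ and $\ell$, such that $p^e y$ kills $Z[\fa, y^2]$ whenever $\sigma \in U$.
\end{proposition}

\begin{proof}
 We first choose the constants. Let $\alpha_1, \dots, \alpha_r$ be $T$-valued cocycles whose classes form a $\Zp$-basis of the intersection of $A$ with the image of $H^1(G_S, T)$. Let $\beta_1, \dots, \beta_s$ be cocycles with values in $\Hom(T, \Zp(1))$ whose classes form a $\Qp$-basis of $B$. Choose cochains $c_{ij}$ with $\dd c_{ij} = \alpha_i \cup \beta_j$.

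 By \eqref{eq:csigma}, the matrix $H(\sigma) = (c_{ij}^\sigma(\sigma))$ is defined and continuous on a neighbourhood of $g$ in $G_S$, and it has rank $r$ at $g$. Using also Lemma \ref{lem:finite}(b), we can find $U$ and an integer $e_0$ such that, for all $\sigma \in U$:
 \begin{enumerate}[(1)]
  \item $p^{e_0} L_v$ lies in the image of $\cF_v$; and if a class in $H^1(G_S, W)$ lies in every $L_v$, then $p^{e_0}$ times it lies in the image of $A$;
  \item $p^{e_0} (\sigma - 1)^{-1}$ preserves $T$, and each $p^{e_0} c_{ij}$ has values in $\Zp(1)$;
  \item if $m \in \Qp^r$ satisfies $2 m H(\sigma) \in \Zp^s$, then $p^{e_0} m \in \Zp^r$.
 \end{enumerate}

 Now let $z \in Z[\fa, y^2]$. Its values are affine functions on $\Delta$, so we may write
 \[ z(h) = \big( \xi \mapsto x(h) + \lambda(\xi)\, a(h) \big), \]
 with $x(h) \in W$ and $a(h) \in W[p^k]$. Then $yz = a$, and the cocycle condition says that
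 \[ \dd a = 0, \qquad \dd x = -\lambda \cup a. \]
 Both $x$ and $a$ vanish on $G_\ell$, so $a$ factors through $G_S$. For $v \in S$, both restrict to cocycles on $G_v$ with classes in $L_v$.

 We now multiply $z$ by $p^{e_0}$ three times, keeping the same notation. After the first multiplication, (1) shows that each $x|_{G_v}$ has class in the image of $\cF_v$. It also shows that $a$ is cohomologous to the reduction of $\alpha = \sum m_i \alpha_i$, for some $m \in \Qp^r$.

 Since $a$ and $\alpha^\sigma$ both vanish at $\sigma$, they differ by $\dd w$ for some $w \in W$ fixed by $\sigma$. This $w$ is killed by $p^{e_0}$, by (2). So after the second multiplication we have
 \[ a = \alpha^\sigma \bmod T. \]
 As $p^k a = 0$, the cocycle $p^k \alpha^\sigma$ has values in $T$, and hence $p^k m \in \Zp^r$. After the third multiplication we have $p^k m \in p^{e_0} \Zp^r$.

 Fix $j$, and let $\bar c$ be the reduction of $\sum_i m_i c_{ij}^\sigma$ modulo $\Zp(1)$. By (2) it has values in $\mu_{p^k}$. By \eqref{eq:csigma} it satisfies $\dd \bar c = a \cup \beta_j$. The cochains $x \cup \beta_j$ and $\lambda \cup \bar c$ therefore both have coboundary $-\lambda \cup a \cup \beta_j$. So
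 \[ \omega = x \cup \beta_j - \lambda \cup \bar c \]
 is a $2$-cocycle of $G_{S \cup \{\ell\}}$ with values in $\mu_{p^\infty}$, and its local invariants sum to zero.

 At $v \in S$ we have $\lambda = 0$, and the invariant vanishes because $\beta_j$ is orthogonal to $\cF_v$. The invariant at $\infty$ is killed by $2$. Hence the invariant at $\ell$ is killed by $2$.

 On $G_\ell$ we have $x = 0$ and $a = 0$. So $\omega = -\lambda \cup \bar c$ there, and $\bar c$ is an unramified homomorphism to $\mu_{p^k} \subset \QQ_\ell^\times$. It is the Kummer class of a unit, whose order modulo $p^k$-th powers equals the order of $\bar c(\sigma)$. Under local reciprocity, $\lambda$ identifies the units modulo $p^k$-th powers with $\ZZ/p^k$. The invariant at $\ell$ thus has the same order as $\bar c(\sigma)$, and we obtain $2 \bar c(\sigma) = 0$.

 This holds for every $j$, so $2 m H(\sigma) \in \Zp^s$. By (3) and (2), the cocycle $p^{2e_0} \alpha^\sigma$ has values in $T$; that is, $p^{2e_0} a = 0$. We may therefore take $e = 5e_0$.
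\end{proof}

\subsection{Newton polygons}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
 Take $t$, $U$ and $e$ as above. Let $n = et$, and let $\Omega$ be the set of $\psi$ congruent to $1$ modulo $p^{n + t + 1}$. Suppose that $\sigma \in U$.

 The dual of Proposition \ref{prop:recip} is the inclusion $p^e y X \subseteq y^2 X + \fa X$. Apply this to $t$ generators of $X_{\fm}$, and lift the coefficients to polynomials in a variable $Y$ mapping to $y$. We find $t \times t$ matrices $P$ over $\Zp[[\Theta]][Y]$ and $P'$ over $\fa[Y]$ such that
 \[ F(Y) = \det\big( p^e Y - Y^2 P - P' \big) \]
 has the property that $F(y)$ kills $X_{\fm}$, and hence $Z_{\fm}$. Let $F_\psi \in \Zp[Y]$ be the specialisation of $F$ at $\psi$. Then $F_1 = Y^t f(Y)$ for a polynomial $f \in \Zp[Y]$ with $f(0) = p^n$. For $\psi \in \Omega$ we have
 \begin{equation}
  \label{eq:cong}
  F_\psi \equiv Y^t f(Y) \pmod{p^{n + t + 1}}.
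 \end{equation}

 Suppose that $H^1_{\cF(\psi)}(V_\psi \otimes \chi) \ne 0$, with $\psi \in \Omega$ and $\chi$ in the $i$-th layer. Put $\pi = \chi(\gamma) - 1$. We claim that $F_\psi(\pi) = 0$.

 Let $\Phi$ be the $p^i$-th cyclotomic polynomial. The subspace of $C(\Delta, V_\psi)$ killed by $\Phi(\gamma)$ is isomorphic to $V_\psi \otimes \chi$, with $\gamma$ acting as $\chi(\gamma)$. This gives a map $V_\psi \otimes \chi \to \bW$ whose kernel is a lattice. By \eqref{eq:atl}, a non-zero Selmer class is represented by a cocycle $z$ vanishing on $G_\ell$. Every multiple $p^{-h} z$ then maps to an element of $Z$. This element is killed by $\ker \psi$, by $\Phi(\gamma)$ and by a power of $p$, so it lies in $Z_{\fm}$. It follows that $F_\psi(\pi) p^{-h} z$ has values in a fixed lattice for all $h$, which proves the claim.

 The valuation of $\pi$ is $1/(p^{i-1}(p - 1)) \le 1$. So \eqref{eq:cong} gives
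 \[ v_p(f(\pi)) > n = v_p(f(0)). \]
 This can only happen if $-v_p(\pi)$ is a slope of the Newton polygon of $f$. That polygon starts at height $n$, and its vertices have non-negative integer heights, so it has at most $n$ negative slopes. Different layers give different values of $v_p(\pi)$, and $f$ does not depend on $\psi$. We may therefore take $I$ to be the set of layers for which $-v_p(\pi)$ is a slope.
\end{proof}

\section{Selmer groups and $L$-functions}
\label{sect:selmer}

\subsection{The main theorem}

We now let $E$ be a finite extension of $\Qp$, and $V$ an irreducible representation of $G_S$ over $E$ which is de Rham at $p$. For a Dirichlet character $\chi$, we regard $V \otimes \chi$ as a representation over $E(\chi)$, and dimensions are taken over this field. The integer $\delta$ is defined as in \eqref{eq:delta}.

\begin{definition}
 \label{def:minimal}
 Let $\chi$ be a Dirichlet character, and let $\Sigma$ consist of $S$ and the primes dividing its conductor. We say that $\chi$ is \emph{minimal} for $V$ if, for \emph{every} $j \in \ZZ$, the representation $M = V(j) \otimes \chi$ has the following properties:
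 \begin{enumerate}[(a)]
  \item $\dim H^1_\f(\QQ, M) = \max(0, \delta(M))$;
  \item the map $H^1_\f(\QQ, M) \to H^1(\Qp, M)$ is injective;
  \item the map $H^2(G_\Sigma, M) \to \bigoplus_{v \in \Sigma} H^2(\QQ_v, M)$ is an isomorphism.
 \end{enumerate}
\end{definition}

By (c), $H^2(G_\Sigma, M)$ vanishes whenever there is no local obstruction. This is the form of Jannsen's conjecture referred to in the introduction.

\begin{assumption}
 \label{ass:V}\
 \begin{enumerate}[(i)]
  \item Complex conjugation does not act on $V$ as $\pm 1$.
  \item No twist $V(j)$ has a non-zero symmetric $E$-bilinear equivariant pairing with values in $E(1)$.
 \end{enumerate}
\end{assumption}

\begin{theorem}
 \label{thm:main}
 Suppose that $V$ satisfies Assumption \ref{ass:V}, and let $\varepsilon > 0$. Then there is an integer $n$ such that the following holds for all sufficiently large $k$. There is a subset of $\cP_k$, of relative density at least $\nu(V) - \varepsilon$, such that for each $\ell$ in this subset, all but at most $n$ of the $k$ layers consist of characters which are minimal for $V$.
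\end{theorem}

\begin{proof}
 We may assume that $\nu(V) > 0$. As a representation over $\Qp$, $V$ is a sum of copies of one irreducible representation $V_0$. Then $V_0$ has the same set $G_\infty^\circ$ as $V$, it satisfies (i), and $\delta(V_0(j))$ is a positive multiple of $\delta(V(j))$. Moreover $V \otimes \chi$ is a direct summand of a sum of copies of $V_0 \otimes \chi$. So the vanishing of a Bloch--Kato or cyclotomic Selmer group passes from $V_0$ to $V$.

 We claim that if $V_0(j) \cong V_0(j)'$, then there is such an isomorphism given by an alternating pairing. Otherwise every equivariant pairing on $V_0(j)$ with values in $\Qp(1)$ is symmetric. Every element of $D = \End_{G_S}(V_0)$ is then self-adjoint, so $D$ is a field. The idempotents of $D \otimes E$ split $V_0(j) \otimes E$ into an orthogonal sum of irreducible representations. One of these is $V(j)$, which contradicts (ii).

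 Let $\mathcal{J}$ be the set of integers $j$ for which $H^1_\f(\Qp, V(j))$ and $H^1_\f(\Qp, V(j)')$ are both non-zero. It is finite, since the first group vanishes for $j \ll 0$ and the second for $j \gg 0$. For $j \in \mathcal{J}$, let $M_j$ be $V_0(j)$ if $\delta(V_0(j)) \le 0$, and $V_0(j)'$ otherwise. Then $\delta(M_j) \le 0$. By the claim, the Bloch--Kato structure on $M_j$ falls under case (i) or (iii) of Theorem \ref{thm:nondeg}.

 By Theorems \ref{thm:nondeg} and \ref{thm:uniform}, for almost all $g \in G_\infty^\circ$ the pairing $h_g$ is non-degenerate for each of the following:
 \begin{itemize}
  \item the Bloch--Kato structure on $M_j$, for every $j \in \mathcal{J}$;
  \item the cyclotomic structures on $(V_0)_\psi$ and $(V_0')_\psi$, for every $\psi \in \cW$.
 \end{itemize}
 Fix such a $g$, and apply Theorem \ref{thm:descent} to each of these structures. As $\cW$ is compact, finitely many of the resulting neighbourhoods $\Omega$ cover it. Intersecting the corresponding sets $U$ and adding the bounds, we obtain a compact open $U_g \ni g$ and an integer $n_g$. If $\ell \in \cP_k$ has a Frobenius element in $U_g$, then all of the above twisted Selmer groups vanish outside a set of at most $n_g$ layers.

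 Let $\chi$ lie in one of the remaining layers, and note that $\chi^{-1}$ lies in the same one. We check that $\chi$ is minimal. Put $M = V(j) \otimes \chi$. Neither $M$ nor $M'$ has Galois invariants, and both have trivial cyclotomic Selmer group.

 The kernel of the map in (b) is contained in the cyclotomic Selmer group of $M$, so it is zero. By Poitou--Tate duality, the kernel of the map in (c) is dual to the group of locally trivial classes in $H^1(G_\Sigma, M')$, and its cokernel is dual to $H^0(G_\Sigma, M')$. Both are zero.

 For (a), formula \eqref{eq:delta} shows that it suffices to prove that one of $H^1_\f(\QQ, M)$ and $H^1_\f(\QQ, M')$ vanishes. If $j \in \mathcal{J}$, this was arranged above. If $j \notin \mathcal{J}$, then one of $M$ and $M'$ has trivial local condition at $p$. Its Bloch--Kato Selmer group is then contained in its cyclotomic Selmer group, which is zero.

 Finally we count the primes. By the regularity of Haar measure, there is a finite union $U$ of sets $U_g$ such that $U \cap G_\infty$ has measure at least $\nu(V) - \varepsilon$. Let $n$ be the largest of the corresponding $n_g$. The set $U$ is a union of cosets of an open normal subgroup $G_0$ of $G_S$. For large $k$, the subgroup fixing $K_k$ has the same image in $G_S/G_0$ as $G_\infty$. By Chebotarev's theorem, the primes in $\cP_k$ with a Frobenius element in $U$ then have relative density at least $\nu(V) - \varepsilon$.
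\end{proof}

\begin{remark}
 Exceptional layers do occur. Let $p = 2$, and let $V$ come from an elliptic curve with root number $-1$. The first layer consists of a quadratic character which does not change the root number. The twisted Selmer group then has odd dimension, by the parity theorem of \cite{Monsky}, whereas $\delta = 0$.
\end{remark}

If we allow one fixed extra prime in the conductor, most of the hypotheses disappear.

\begin{corollary}
 \label{cor:every}
 Let $V$ be an absolutely irreducible representation of $G_S$, de Rham at $p$, on which complex conjugation is not scalar. Then infinitely many even Dirichlet characters are minimal for $V$.
\end{corollary}

\begin{proof}
 Let $\eta$ be a character of odd prime order $r \ne p$ and prime conductor $\ell_0 \notin S$. Add $\ell_0$ to $S$. The representation $V \otimes \eta$ satisfies Assumption \ref{ass:V}, since the inertia group at $\ell_0$ acts on it by $\eta$, and on its dual by $\eta^{-1} \ne \eta$.

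 This inertia group has pro-$p$ image in $\Gal(K_\infty/\QQ)$. So its pro-$r$ Sylow subgroups lie in $G_\infty$, and they contain elements acting on $V \otimes \eta$ by a scalar different from $1$. Hence $\nu(V \otimes \eta) > 0$. We now apply Theorem \ref{thm:main} to $V \otimes \eta$, with $\varepsilon < \nu(V \otimes \eta)$ and $k > n$.
\end{proof}

\subsection{The density $\nu(V)$}

\begin{lemma}
 \label{lem:nu}
 Suppose that the Zariski closure of the image of $G_S$ in $\GL(V)$ lies between $H$ and $\mathbf{G}_m \cdot H$, where $H$ is a connected semisimple group and $0$ is not a weight of $H$ on $V$. Then $\nu(V) = 1$.
\end{lemma}

\begin{proof}
 Let $J$ be the image of $G_\infty$, a compact $p$-adic Lie group. Since $G_S/G_\infty$ is solvable and $H$ is connected and perfect, the Zariski closure of every open subgroup of $J$ contains $H$.

 Suppose that the analytic function $\det(g - 1)$ vanishes on a subset of $J$ of positive measure. Then it vanishes on a coset of an open subgroup, and hence on $zH$ for some scalar $z$. For $t$ in a maximal torus of $H$, we have $\det(zt - 1) = \prod_\mu (z\mu(t) - 1)$, where $\mu$ runs over the weights. None of these factors is identically zero, a contradiction.
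\end{proof}

For example, the lemma applies to the odd symmetric powers of the representation attached to a non-CM newform of weight at least $2$. It also applies to the Tate module of an abelian variety with monodromy group $\GSp_{2g}$.

\subsection{Automorphic representations of $\GSp_4$}

Let $\Pi$ be a cuspidal automorphic representation of $\GSp_4$ over $\QQ$ which is discrete series at $\infty$ of weight $(k_1, k_2)$, with $k_1 \ge k_2 \ge 3$, and non-endoscopic in the sense of \cite[\S 10.1]{LSZ}. Put $w = k_1 + k_2 - 3$. Let $p$ be any prime, and let $S$ contain $p$ and the primes where $\Pi$ is ramified.

We use the following known facts, which are recalled in \cite[\S\S 10.1, 11.2]{LSZ}. The four-dimensional representation $W_\Pi$ of $G_S$ is de Rham at $p$, with Hodge numbers $\{0, k_2 - 2, k_1 - 1, w\}$, and $d^+(W_\Pi) = 2$. Moreover $\Pi$ transfers to a cuspidal representation of $\GL_4$. We write $L(W_\Pi \otimes \chi, s)$ for the finite part of the $L$-function of the corresponding twist of this transfer, normalised so that its centre is $(w + 1)/2$.

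\begin{theorem}
 \label{thm:gsp4}
 Suppose that the image of $W_\Pi$ is Zariski dense in $\GSp_4$, and let $\varepsilon > 0$. Then there is an integer $n$ such that, for all large $k$, there is a subset of $\cP_k$ of relative density at least $1 - \varepsilon$ with the following property. For each $\ell$ in this subset, all but at most $n$ of the $k$ layers consist of characters $\chi$ satisfying the statements below, for every $q \in \ZZ$.
 \begin{enumerate}[(a)]
  \item The group $H^1_\f(\QQ, W_\Pi^*(-q) \otimes \chi)$ has dimension $2$ if $q < 0$, dimension $1$ if $0 \le q \le k_2 - 3$, and dimension $0$ otherwise.
  \item The representation $W_\Pi^*(-q) \otimes \chi$ has properties (b) and (c) of Definition \ref{def:minimal}.
  \item If $q + 1 \ne (w + 1)/2$, then
  \[ \dim H^1_\f\big(\QQ, W_\Pi^*(-q) \otimes \chi\big) = \ord_{s = q + 1} L\big(W_\Pi \otimes \chi^{-1}, s\big). \]
 \end{enumerate}
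 In particular, if $k_1 - k_2$ is odd, the rank part of the Bloch--Kato conjecture holds for $W_\Pi^* \otimes \chi$ at every integer.
\end{theorem}

\begin{proof}
 The standard representation of $\Sp_4$ is irreducible, has no zero weight, and has no non-zero invariant symmetric form. So $W_\Pi^*$ satisfies Assumption \ref{ass:V}, and $\nu(W_\Pi^*) = 1$ by Lemma \ref{lem:nu}. We have
 \[ \delta(W_\Pi^*(-q)) = \#\big\{ h \in \{0, k_2 - 2, k_1 - 1, w\} : h > q \big\} - 2. \]
 Parts (a) and (b) therefore follow from Theorem \ref{thm:main}.

 For (c), the completed $L$-function
 \[ \Gamma_{\CC}(s)\, \Gamma_{\CC}(s - k_2 + 2)\, L(W_\Pi \otimes \chi^{-1}, s) \]
 is entire. It has no zeros in $\Re(s) \ge w/2 + 1$, by the theorem of Jacquet and Shalika \cite{JS}. By the functional equation, it has none in $\Re(s) \le w/2$ either. The only possible integer between these regions is the centre.

 At any other integer $s = q + 1$, the order of vanishing of $L$ is thus the order of the pole of the gamma factor. This is $2$ for $q < 0$, it is $1$ for $0 \le q \le k_2 - 3$, and it is $0$ otherwise, in agreement with (a). If $k_1 - k_2$ is odd, then $w$ is even and the centre is not an integer.
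\end{proof}

The range $0 \le q \le k_2 - 3$ is the one in which the Lemma--Eisenstein classes of \cite{LSZ} are constructed. For the twists in Theorem \ref{thm:gsp4}, the Selmer group in this range is thus a line, whether or not those classes vanish. Whether they span it remains open here.

\end{document}
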